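\documentclass{amsart}

\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}{Claim}[theorem]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{prob}{Problem}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\bV}{{\bf V}}
\newcommand{\ZF}{{\rm ZF}}
\newcommand{\DC}{{\rm DC}}
\newcommand{\BP}{{\rm BP}}
\newcommand{\add}{{\rm\bf add}}
\newcommand{\cof}{{\rm\bf cof}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\dom}{{\rm dom}}
\newcommand{\id}{{\rm id}}
\newcommand{\cf}{{\rm cf}}
\newcommand{\rest}{{\restriction}}
\newcommand{\lbv}{[\![}
\newcommand{\rbv}{]\!]}

\begin{document}

\title{The Baire property and long dependent choices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{03E35, 03E25, 03E40, 03E15}

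\begin{abstract}
We prove that for every infinite cardinal $\kappa$ there is a ccc forcing
extension with an inner model of $\ZF+\DC_\kappa$ in which all sets of reals
have the Baire property. No large cardinals are used. The case
$\kappa=\omega_1$ answers a question of Woodin. The forcing is a long
iteration of amalgamations and Hechler forcing, and its chain condition is
derived from its automorphisms.
\end{abstract}

\maketitle

\section{Introduction}
Starting from an inaccessible cardinal, Solovay \cite{So70} built a model of
$\ZF+\DC$ in which every set of reals is Lebesgue measurable and has the Baire
property. Shelah showed that the inaccessible is needed only for measure, and
that measurability tolerates very little choice. Let $\BP$ be the statement
that all sets of reals have the Baire property.

\begin{theorem}[Shelah \cite{Sh:176}; for (2) see also Raisonnier \cite{Ra84}]
\label{shelah}
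\
\begin{enumerate}
\item If $\ZF$ is consistent, then so is $\ZF+\DC+\BP$.
\item In $\ZF+\DC$, a sequence of $\omega_1$ distinct reals yields a
non-measurable set. In particular, $\DC_{\omega_1}$ yields one.
\end{enumerate}
\end{theorem}

The forcing for (1) is made homogeneous by amalgamation, and it remains ccc
because its initial stages are {\em sweet} (see \cite{JuRo} for an
exposition). Stern \cite{St85} and Ros{\l}anowski and Shelah
\cite{RoSh:672,RoSh:845,RoSh:856} studied variants of sweetness and asked
which forcing notions can take part in this construction. Whatever iterands
are used, the method is tied to iterations of length $\omega_1$. Among any
$\omega_1$ conditions of a sweet forcing, infinitely many have a common
extension, and this already fails for the product of $\omega_1$ Cohen
forcings. The resulting models contain all countable sequences of reals, but
do not satisfy $\DC_{\omega_1}$. This led to the following question.

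\begin{prob}[Woodin; see \cite{JuSh:446}, \cite{GHS}]
\label{woodin}
Is $\ZF+\DC_{\omega_1}+\BP$ consistent?
\end{prob}

A positive answer was announced by Judah and Shelah \cite{JuSh:446}, but the
later paper of Golshani, Horowitz and Shelah \cite{GHS} lists the question as
open. We use nothing from \cite{JuSh:446}. Recently Shelah \cite{Sh:1257}
combined $\DC_{\omega_1}$, and stronger forms of choice, with measurability
modulo certain other ideals. That work relies on forcing notions with very few
generic reals, so it does not apply to the meager ideal $\cM$. We know of no
earlier result on $\BP$ with $\DC_\kappa$ for $\kappa\geq\omega_2$.

We show that $\BP$ is compatible with dependent choices of any prescribed
length.

\begin{theorem}
\label{main}
Let $\lambda$ be a regular uncountable cardinal. There is a ccc forcing
extension of the universe in which the following hold.
\begin{enumerate}
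\item Every set of reals definable from a sequence of ordinals of length less
than $\lambda$ has the Baire property.
\item $\add(\cM)=\cof(\cM)=\lambda$.
\item For every infinite cardinal $\kappa<\lambda$ there is an inner model of
$\ZF+\DC_\kappa+\BP$ which is closed under $\kappa$--sequences.
\end{enumerate}
\end{theorem}

Thus the consistency of $\ZF$ implies that of $\ZF+\DC_{\omega_1}+\BP$, of
$\ZF+\DC_{\omega_2}+\BP$, of $\ZF+\DC_{\aleph_\omega}+\BP$, and so on. The
inner model has to depend on $\kappa$, since the conjunction of all
$\DC_\kappa$ is equivalent to the axiom of choice (L\'evy \cite{Le64}).

The homogeneity argument is Solovay's, and the use of amalgamation and Hechler
forcing is Shelah's. What is new is the proof of the chain condition. In a
sweet forcing, an uncountable set of conditions contains a convergent sequence
$p_n\to p$, and $p$ forces that almost all $p_n$ belong to the generic filter
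$G$. In a long iteration this fails, because each $p_n$ also makes demands on
coordinates of its own. We meet those demands by moving the coordinates. In
$\bV[G]$ we find automorphisms $\rho_n\in\bV$ which fix $p$ and satisfy
$\rho_n(p_n)\in G$ for almost all $n$. This still makes $p$ compatible with
$p_n$. The $\rho_n$ can be made to fix a given name for a real and to extend
automorphisms chosen at an earlier stage, which is what amalgamation requires.

The paper is arranged as follows. In Section 2 we define the iteration and
show that it has many automorphisms. In Section 3 we prove that it is ccc
(Theorem \ref{ccc}). In Section 4 we deduce Theorem \ref{main}.
\medskip

\noindent{\bf Notation}\quad For undefined terms see Jech \cite{J}. We force
with complete Boolean algebras and use the Boolean order, so stronger
conditions are smaller.
\begin{enumerate}
\item {\em Embedding} means complete embedding. We write $B\lessdot Q$ when
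$B$ is a complete subalgebra of $Q$, and then $\pi_B(q)=\min\{b\in B:q\leq
b\}$. For $b\in B$ we have $b\wedge q\neq0$ if and only if
$b\wedge\pi_B(q)\neq0$.
\item {\em Generic} means generic over $\bV$ unless stated otherwise. If
$e:P\to Q$ is an embedding and $G\subseteq Q$ is generic, then so is
$e^{-1}[G]\subseteq P$.
\item A name $\dot g$ for an element of $\omega^\omega$ is identified with the
matrix $\langle\lbv\dot g(i)=k\rbv:i,k<\omega\rangle$. Automorphisms act on
such names entrywise.
\item Functions are sets of pairs, so a map into an algebra is also a map into
any larger algebra. An equation between partial functions includes the
equality of their domains.
\item {\em For almost all $n$} means for all but finitely many $n<\omega$.
\item $\DC_\kappa$ is the following statement. If for every $s\in X^{<\kappa}$
there is $y\in X$ with $s\mathrel{R}y$, then there is $h\in X^\kappa$ with
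$(h\rest\alpha)\mathrel{R}h(\alpha)$ for all $\alpha<\kappa$.
\end{enumerate}

\noindent{\bf Basic convention:} The ground model $\bV$ satisfies ZFC, and
$\lambda$ is a fixed regular uncountable cardinal.

\section{An iteration with many automorphisms}
Each step of the iteration consists of an amalgamation followed by Hechler
forcing. We first recall these two operations.

\begin{definition}
\label{amalgam}
Let $Q$ be a complete Boolean algebra.
\begin{enumerate}
\item A {\em partial embedding of $Q$} is an embedding $f:B\to Q$ with
$B\lessdot Q$. We put $\hat f=f\circ\pi_B:Q\to Q$.
\item Let $\langle f_t:t\in T\rangle$ be partial embeddings of $Q$. Force with
$Q$, obtaining $G$, and then with the finite support product of the posets
\[\{q\in Q:\hat f_t(q)\in G\}\qquad(t\in T).\]
The complete algebra $S\supseteq Q$ of this composition is the {\em amalgam}
of the family.
\item The $t$--th factor is the quotient of $Q$ by the generic filter
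$f_t^{-1}[G]$ on $\dom(f_t)$, so it adds a generic filter $G_t\subseteq Q$. We
put $u_t(q)=\lbv q\in\dot G_t\rbv$.
\item A {\em monomial} is an element of $S$ of the form
$p\wedge\bigwedge_{t\in F}u_t(q_t)$, where $F\subseteq T$ is finite and
$p,q_t\in Q$.
\end{enumerate}
\end{definition}

The standard properties of quotients give the following.
\begin{enumerate}
\item[(A1)] $u_t:Q\to S$ is an embedding which extends $f_t$.
\item[(A2)] Monomials are closed under finite meets, and the nonzero ones are
dense in $S$.
\item[(A3)] $\pi_Q\big(p\wedge\bigwedge_{t\in F}u_t(q_t)\big)=
p\wedge\bigwedge_{t\in F}\hat f_t(q_t)$.
\end{enumerate}

\begin{lemma}
\label{criterion}
Let $\varphi$ be a permutation of $T$, and let $\rho$ and $\theta_t$ (for
$t\in T$) be automorphisms of $Q$ such that
$f_{\varphi(t)}\circ\theta_t=\rho\circ f_t$ for all $t$. Then $\rho$ extends
to an automorphism $\psi$ of $S$ with $\psi\circ
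u_t=u_{\varphi(t)}\circ\theta_t$ for all $t$.
\end{lemma}

\begin{proof}
The map $\theta_t$ carries $\dom(f_t)$ onto $\dom(f_{\varphi(t)})$, so $\hat
f_{\varphi(t)}\circ\theta_t=\rho\circ\hat f_t$. By (A3),
\[p\wedge\bigwedge_{t\in F}u_t(q_t)=0\quad\Longleftrightarrow\quad
\rho(p)\wedge\bigwedge_{t\in F}u_{\varphi(t)}(\theta_t(q_t))=0.\]
By Sikorski's extension criterion, the prescribed maps define an automorphism
of the subalgebra generated by the monomials. This subalgebra is dense in $S$,
so the automorphism extends to $S$.
\end{proof}

A Hechler condition is a pair $(s,g)\in\omega^{<\omega}\times\omega^\omega$.
The condition $(s',g')$ is stronger than $(s,g)$ if $s\subseteq s'$, $g\leq
g'$ pointwise, and $s'(i)\geq g(i)$ for $i\in\dom(s')\setminus\dom(s)$. The
generic real is dominating, and its sequence of parities is a Cohen real.

For a complete algebra $S$, let $S^+\supseteq S$ be the complete algebra of
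$S$ followed by Hechler forcing. Let $[s,\dot g]\in S^+$ be the truth value of
``$(s,\dot g)$ belongs to the Hechler generic filter''. The nonzero elements
$p\wedge[s,\dot g]$ with $p\in S$ are dense in $S^+$. If $S$ is ccc, then so
is $S^+$. Every automorphism $\psi$ of $S$ extends to an automorphism $\psi^+$
of $S^+$ with $\psi^+([s,\dot g])=[s,\psi(\dot g)]$.

The next lemma expresses the sweetness of Hechler forcing (compare
\cite[\S7]{Sh:176} and \cite[Definition 4.2.1]{RoSh:672}).

\begin{lemma}
\label{hechler}
If $g_n\to g$ pointwise, then $(s,g)$ forces that $(s,g_n)$ belongs to the
generic filter for almost all $n$.
\end{lemma}

\begin{proof}
Let $(s',g')$ be stronger than $(s,g)$. Choose $m$ such that $g_n$ and $g$
agree on $\dom(s')$ for all $n\geq m$. By convergence, the pointwise supremum
$h$ of $g'$ and all $g_n$ belongs to $\omega^\omega$. Now $(s',h)$ is stronger
than $(s',g')$ and than each $(s,g_n)$ with $n\geq m$.
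\end{proof}

\begin{definition}
\label{iteration}
By recursion on $\alpha\leq\lambda$ we define a $\lessdot$--increasing chain
of complete algebras $Q_\alpha$, and sets $E(\beta,\alpha)$ of embeddings
$Q_\beta\to Q_\alpha$ for $\beta\leq\alpha$.
\begin{enumerate}
\item $Q_0=\{0,1\}$.
\item Once $Q_\alpha$ and the sets $E(\beta,\alpha)$ for $\beta<\alpha$ are
defined, let $\Gamma_\alpha$ be the group of all automorphisms $\rho$ of
$Q_\alpha$ such that
\[\{\rho\circ e:e\in E(\beta,\alpha)\}=E(\beta,\alpha)\quad
\mbox{for all }\beta<\alpha.\]
Put $E(\alpha,\alpha)=\Gamma_\alpha$.
\item A partial embedding $f$ of $Q_\alpha$ is {\em admissible} if there are
$\beta<\alpha$, embeddings $e,e'\in E(\beta,\alpha)$ and a countable
$X\subseteq Q_\alpha$ such that
\begin{itemize}
\item $\dom(f)$ is completely generated by $e[Q_\beta]\cup X$, and
\item $f\circ e=e'$.
\end{itemize}
We call $(\beta,e,e',X)$ a {\em witness} for $f$.
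\item Let $T_\alpha$ be the set of pairs $t=(f,k)$ with $f$ admissible and
$k<\omega$, and write $f_t=f$. Let $S_\alpha$ be the amalgam of $\langle
f_t:t\in T_\alpha\rangle$, with embeddings $u_t:Q_\alpha\to S_\alpha$. Put
$Q_{\alpha+1}=S_\alpha^+$ and, for $\beta\leq\alpha$,
\[E(\beta,\alpha+1)=E(\beta,\alpha)\cup
\{u_t\circ e:t\in T_\alpha,\ e\in E(\beta,\alpha)\}.\]
\item If $\alpha$ is a limit, then $Q_\alpha$ is the completion of
$\bigcup_{\gamma<\alpha}Q_\gamma$, and
$E(\beta,\alpha)=\bigcup_{\beta\leq\gamma<\alpha}E(\beta,\gamma)$ for
$\beta<\alpha$.
\end{enumerate}
We write $\pi_\gamma$ for $\pi_{Q_\gamma}$.
\end{definition}

The sets $E(\beta,\alpha)$ increase with $\alpha$ and contain the inclusion
map of $Q_\beta$. If $f$ is an admissible partial embedding of $Q_\alpha$ and
$\rho\in\Gamma_\alpha$, then $\rho\circ f$ is admissible.

\begin{lemma}
\label{basic}
\begin{enumerate}
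\item If $e\in E(\gamma,\alpha)$ and $e'\in E(\beta,\gamma)$, then $e\circ
e'\in E(\beta,\alpha)$.
\item If $\psi$ is an automorphism of $S_\alpha$ given by \ref{criterion},
where $\rho$ and all $\theta_t$ belong to $\Gamma_\alpha$, then
$\psi^+\in\Gamma_{\alpha+1}$.
\item Let $\rho\in\Gamma_\alpha$ and $T'\subseteq T_\alpha$. Suppose that for
$t\in T'$ we are given $\theta_t\in\Gamma_\alpha$ with
$f_t\circ\theta_t=\rho\circ f_t$. Then $\rho$ extends to an automorphism
$\psi$ of $S_\alpha$ such that $\psi^+\in\Gamma_{\alpha+1}$ and $\psi\circ
u_t=u_t\circ\theta_t$ for all $t\in T'$.
\item Let $\alpha$ be a limit. If $\rho_\gamma\in\Gamma_\gamma$ are given for
cofinally many $\gamma<\alpha$ and extend one another, then their union
extends to a member of $\Gamma_\alpha$.
\item If $\beta\leq\alpha$, then every member of $\Gamma_\beta$ extends to a
member of $\Gamma_\alpha$.
\end{enumerate}
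\end{lemma}

\begin{proof}
(1)\quad For $\gamma=\alpha$ this follows from the definition of the group
$\Gamma_\alpha$. For fixed $\gamma$, continue by induction on $\alpha$.

(2)\quad For $\beta\leq\alpha$, composition with $\psi$ maps $E(\beta,\alpha)$
onto itself. It also maps $\{u_t\circ e:e\in E(\beta,\alpha)\}$ onto
$\{u_{\varphi(t)}\circ e:e\in E(\beta,\alpha)\}$. Hence it permutes
$E(\beta,\alpha+1)$.

(3)\quad For $t,t'\in T_\alpha$ write $t\sim t'$ if $f_t\circ\theta=f_{t'}$
for some $\theta\in\Gamma_\alpha$. This is an equivalence relation. The map
$\varphi_0(f,k)=(\rho\circ f,k)$ is a permutation of $T_\alpha$ which permutes
the $\sim$--classes. By assumption it preserves each class that meets $T'$.
Let $T^*$ be the union of these classes, and define a permutation $\varphi$ to
be the identity on $T^*$ and $\varphi_0$ elsewhere. For $t\in T^*\setminus T'$
we have $t\sim\varphi_0(t)$, so we may choose $\theta_t\in\Gamma_\alpha$ with
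$f_t\circ\theta_t=\rho\circ f_t$. For $t\notin T^*$ let $\theta_t=\id$. Now
apply \ref{criterion} and (2).

(4)\quad The union extends to an automorphism of the completion $Q_\alpha$.
Each $e\in E(\beta,\alpha)$ with $\beta<\alpha$ belongs to $E(\beta,\gamma)$
for one of the given $\gamma$. Then $\rho_\gamma\circ e$ and
$\rho_\gamma^{-1}\circ e$ belong to $E(\beta,\gamma)$ too.

(5)\quad Extend step by step, using (3) with $T'=\emptyset$ and (4).
\end{proof}

\begin{theorem}
\label{homog}
Let $f$ be an admissible partial embedding of $Q_\alpha$ and let
$\alpha+\omega\leq\alpha'\leq\lambda$. Then $f$ extends to some
$\rho\in\Gamma_{\alpha'}$ such that for all $p,q\in Q_\alpha$,
\[p\wedge\hat f(q)\neq0\quad\Longrightarrow\quad p\wedge\rho(q)\neq0.\]
\end{theorem}

\begin{proof}
Let $e_0=u_{(f,0)}\in E(\alpha,\alpha+1)$. By (A1) and (A3), any extension of
$e_0$ extends $f$ and satisfies the displayed implication.

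Suppose that $e_k\in E(\alpha+k,\alpha+k+1)$ has been defined. Then $e_k^{-1}$
is an admissible partial embedding of $Q_{\alpha+k+1}$, with witness
$(\alpha+k,e_k,\id,\emptyset)$. Put
\[e_{k+1}=u_{(e_k^{-1},0)}\in E(\alpha+k+1,\alpha+k+2).\]
Then $e_{k+1}\circ e_k$ is the identity on $Q_{\alpha+k}$, and consequently
$e_{k+2}$ extends $e_k$. So $\bigcup_ke_{2k}$ and $\bigcup_ke_{2k+1}$ are
mutually inverse automorphisms of $\bigcup_kQ_{\alpha+k}$. The first of them
extends to an automorphism $\rho$ of $Q_{\alpha+\omega}$.

Let $\beta<\alpha+\omega$ and $e\in E(\beta,\alpha+\omega)$. For large even
$k$ we have $\rho\circ e=e_k\circ e$ and $\rho^{-1}\circ e=e_{k+1}\circ e$.
These belong to $E(\beta,\alpha+\omega)$ by \ref{basic}(1). Hence
$\rho\in\Gamma_{\alpha+\omega}$, and we finish by \ref{basic}(5).
\end{proof}

\begin{corollary}
\label{orbit}
If $\alpha\leq\lambda$ is a limit, $\gamma<\alpha$ and
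$x\in\bigcup_{\beta<\alpha}Q_\beta$, then
\[\pi_\gamma(x)=\bigvee\{\tau(x):\tau\in\Gamma_\alpha,\
\tau\rest Q_\gamma=\id\}.\]
\end{corollary}

\begin{proof}
Each such $\tau(x)$ is below $\pi_\gamma(x)$. Conversely, let
$0\neq p\leq\pi_\gamma(x)$ with $p,x\in Q_\beta$ and $\gamma<\beta<\alpha$.
The identity on $Q_\gamma$ is an admissible partial embedding of $Q_\beta$.
Theorem \ref{homog} extends it to $\tau\in\Gamma_\alpha$ with
$p\wedge\tau(x)\neq0$.
\end{proof}

\section{The countable chain condition}
Fix a large regular cardinal $\chi$. In this section a {\em model} is a
countable elementary submodel of $H(\chi)$ which has the whole construction of
\ref{iteration} as an element. We often use the following fact.
\begin{enumerate}
\item[$(\circledast)$] Let $N$ be a model, $Q\in N$ a complete ccc algebra and
$D\in N$ a dense subset of $Q$. Then each $x\in Q\cap N$ is the join of a
subset of $D\cap N$. In particular, a generic filter which contains $x$
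contains some $z\in D\cap N$ with $z\leq x$.
\end{enumerate}
The maps $j_n$ below provide our convergent sequences.

\begin{definition}
\label{frame}
A {\em frame} consists of models $M\in N$ and maps $j_n:N\to H(\chi)$ (for
$n<\omega$) with the following properties.
\begin{enumerate}
\item[(a)] Each $j_n$ is the identity on $M$.
\item[(b)] If $\bar a$ is a finite tuple from $N$ and
$H(\chi)\models\phi(\bar a)$, then $H(\chi)\models\phi(j_n\bar a)$ for almost
all $n$.
\item[(c)] If $a\in N\setminus M$, then $j_na\notin N$ for almost all $n$.
\item[(d)] If $\alpha\in M$ is an ordinal of uncountable cofinality and
$\mu=\sup(M\cap\alpha)$, then $j_n\mu\geq\sup(N\cap\alpha)$ for almost all
$n$.
\end{enumerate}
\end{definition}

Note that in (d) we have $\mu\in N\setminus M$.

\begin{lemma}
Any two models $M\in N$ are the models of a frame.
\end{lemma}

\begin{proof}
There are countably many demands in (b)--(d). So it is enough to meet finitely
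many of them by one map which is the identity on $M$. These demands concern a
finite tuple $\bar a$ of distinct members of $N\setminus M$, a formula
$\phi(\bar x)$ with parameters in $M$ which holds of $\bar a$, and finitely
many ordinals $\alpha_i\in M$ of uncountable cofinality. We may assume that
$a_i=\sup(M\cap\alpha_i)$ for each of these $i$. Consider the statement:
\begin{quote}
for every countable set $Y$ and all $\gamma_i<\alpha_i$ there is $\bar x$
satisfying $\phi$, with no entry in $Y$, such that each $x_i$ corresponding to
an $\alpha_i$ is an ordinal $\geq\gamma_i$.
\end{quote}
When $Y$ and the $\gamma_i$ belong to $M$, the tuple $\bar a$ is a witness in
$H(\chi)$. By elementarity the statement holds in $M$, and hence in $H(\chi)$.
Apply it to $Y=N$ and $\gamma_i=\sup(N\cap\alpha_i)$, and map $\bar a$ to the
resulting $\bar x$.
\end{proof}

\begin{definition}
\label{fixing}
Let $N$ be a model and let $\alpha\in N$, $\alpha\leq\lambda$. The group
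$\Gamma^N_\alpha$ consists of all $\rho\in\Gamma_\alpha$ such that
\begin{enumerate}
\item[(a)] $\rho$ fixes every element of $Q_\alpha\cap N$, and
\item[(b)] whenever $\beta\leq\alpha$ is in $N$ and $e\in E(\beta,\alpha)\cap
N$, there is $\rho^e\in\Gamma_\beta$ with $\rho\circ e=e\circ\rho^e$.
\end{enumerate}
\end{definition}

Demand (b) is automatic for $\beta=\alpha$. Since $e$ is injective, $\rho^e$
is unique. By \ref{basic}(1) we have $\rho^e\in\Gamma^N_\beta$ and
$(\rho^e)^{e'}=\rho^{e\circ e'}$ for $e'\in E(\beta',\beta)\cap N$.

\begin{definition}
\label{correction}
Fix a frame, an ordinal $\alpha\leq\lambda$ in $M$, and a generic filter
$G\subseteq Q_\alpha$. A {\em correction for $G$} is a sequence
$\bar\rho=\langle\rho_n:n<\omega\rangle\in\bV[G]$ of members of
$\Gamma^N_\alpha$ such that
\begin{enumerate}
\item[(a)] if $x\in G\cap N$, then $\rho_n(j_nx)\in G$ for almost all $n$, and
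\item[(b)] whenever $\beta\leq\alpha$ is in $M$ and $e\in E(\beta,\alpha)\cap
M$, the sequence $\bar\rho^e=\langle\rho_n^e:n<\omega\rangle$ belongs to
$\bV[e^{-1}[G]]$.
\end{enumerate}
\end{definition}

Each term $\rho_n$ belongs to $\bV$, although the sequence need not. Thus (b)
is not affected by changing finitely many terms. It is again automatic for
$\beta=\alpha$.

For $e$ as in (b), the sequence $\bar\rho^e$ is a correction for $e^{-1}[G]$.
Indeed, if $x\in e^{-1}[G]\cap N$, then for almost all $n$
\[e(\rho_n^e(j_nx))=\rho_n(e(j_nx))=\rho_n(j_n(e(x)))\in G.\]
Demand (b) for $\bar\rho^e$ follows from $(\rho_n^e)^{e'}=\rho_n^{e\circ e'}$.

\begin{lemma}
\label{diagonal}
Fix a frame, a complete algebra $Q\in M$, a generic filter $G\subseteq Q$ and
a group $\Delta\in\bV$ of automorphisms of $Q$. In $\bV[G]$, let $C\subseteq
G\cap N$ be nonempty and closed under finite meets, and let
$A_{k,n}\subseteq\Delta$ for $k,n<\omega$. Assume that for every $k$:
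\begin{itemize}
\item $A_{k+1,n}\subseteq A_{k,n}$ for almost all $n$, and
\item if $x\in C$, then for almost all $n$ some $\rho\in A_{k,n}$ satisfies
$\rho(j_nx)\in G$.
\end{itemize}
Then $\bV[G]$ contains a sequence $\langle\rho_n:n<\omega\rangle$ in $\Delta$
such that, for each $k$ and each $x\in C$, we have $\rho_n\in A_{k,n}$ and
$\rho_n(j_nx)\in G$ for almost all $n$.
\end{lemma}

\begin{proof}
Let $C=\{x_i:i<\omega\}$. Say that $\rho$ is {\em $(k,n)$--good} if $\rho\in
A_{i,n}$ and $\rho(j_nx_i)\in G$ for all $i\leq k$. Apply the assumption to
$x_0\wedge\dots\wedge x_k$ and use \ref{frame}(b). We see that for each $k$ a
$(k,n)$--good automorphism exists for almost all $n$. Let $\rho_n$ be
$(k,n)$--good for the largest possible $k\leq n$, and let $\rho_n=\id$ if
there is no such $k$.
\end{proof}

\begin{theorem}
\label{ccc}
The following hold for every $\alpha\leq\lambda$.
\begin{enumerate}
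\item[$(1)_\alpha$] $Q_\alpha$ is ccc.
\item[$(2)_\alpha$] Let $N$ be a model, let $\beta\leq\alpha$ be in $N$
together with $\alpha$, and let $e\in E(\beta,\alpha)\cap N$. For every
$\sigma\in\Gamma^N_\beta$ there is $\rho\in\Gamma^N_\alpha$ with
$\rho^e=\sigma$.
\item[$(3)_\alpha$] Fix a frame, let $\beta\leq\alpha$ be in $M$ together with
$\alpha$, and let $e\in E(\beta,\alpha)\cap M$. If $G\subseteq Q_\alpha$ is
generic and $\bar\sigma$ is a correction for $e^{-1}[G]$, then there is a
correction $\bar\rho$ for $G$ with $\rho_n^e=\sigma_n$ for almost all $n$.
\end{enumerate}
\end{theorem}

\begin{proof}
We argue by induction on $\alpha$. If $\beta=\alpha$, then
$e\in\Gamma_\alpha$, and $(2)_\alpha$ and $(3)_\alpha$ follow by taking
$\rho=e\circ\sigma\circ e^{-1}$ and $\rho_n=e\circ\sigma_n\circ e^{-1}$. This
settles $\alpha=0$, and below we assume $\beta<\alpha$.

The constant identity sequence is a correction for the generic filter on
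$Q_0$. So $(3)_\gamma$ implies that, for any frame with $\gamma\in M$, every
generic filter on $Q_\gamma$ has a correction.
\medskip

\noindent{\sc Limit step.}\quad Clause $(1)_\alpha$ is the theorem of Solovay
and Tennenbaum \cite{SoTe71} that the direct limit of a continuous
$\lessdot$--chain of ccc algebras is ccc.

For $(2)_\alpha$, choose $\alpha_0<\alpha_1<\cdots$ cofinal in $N\cap\alpha$
and belonging to $N$, with $e\in E(\beta,\alpha_0)$. By the inductive
hypothesis there are $\rho_k\in\Gamma^N_{\alpha_k}$ such that
$\rho_0^e=\sigma$ and $\rho_{k+1}$ extends $\rho_k$. By \ref{basic}(4,5) their
union extends to some $\rho\in\Gamma_\alpha$. This $\rho$ fixes the elements
of $N\cap\bigcup_{\gamma<\alpha}Q_\gamma$, so by $(\circledast)$ it fixes all
elements of $N\cap Q_\alpha$. Each $e'\in E(\beta',\alpha)\cap N$ with
$\beta'<\alpha$ belongs to some $E(\beta',\alpha_k)$. Therefore
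$\rho\in\Gamma^N_\alpha$, and $\rho^e=\sigma$.

For $(3)_\alpha$, now choose $\alpha_0<\alpha_1<\cdots$ cofinal in
$M\cap\alpha$ and belonging to $M$, with $e\in E(\beta,\alpha_0)$. Working in
$\bV[G]$, use the inductive hypothesis to choose corrections $\bar\rho^k$ for
$G\cap Q_{\alpha_k}$ such that $(\rho^0_n)^e=\sigma_n$ for almost all $n$ and,
for each $k$, $\rho^{k+1}_n$ extends $\rho^k_n$ for almost all $n$. Put
\[A_{k,n}=\{\rho\in\Gamma^N_\alpha:\rho\mbox{ extends }\rho^k_n\}.\]
These sets are nonempty by $(2)_\alpha$.

\begin{claim}
\label{cllimit}
Let $k<\omega$ and $x\in G\cap N$. Then for almost all $n$ some $\rho\in
A_{k,n}$ satisfies $\rho(j_nx)\in G$.
\end{claim}

\begin{proof}[Proof of the Claim]
Suppose first that $\cf(\alpha)=\omega$. Then the $\alpha_l$ are cofinal in
$\alpha$. By $(\circledast)$ there are $l\geq k$ and $z\in G\cap N\cap
Q_{\alpha_l}$ with $z\leq x$. For almost all $n$ we have $A_{l,n}\subseteq
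A_{k,n}$, $j_nz\leq j_nx$ and $\rho^l_n(j_nz)\in G$. For such $n$ any $\rho\in
A_{l,n}$ will do.

Now suppose that $\cf(\alpha)>\omega$. Let $\mu=\sup(M\cap\alpha)$ and
$\gamma=\sup(N\cap\alpha)<\alpha$. The set
\[\Big\{z\in Q_\alpha\setminus\{0\}:\pi_\mu(z)\in
\bigcup_{\xi<\mu}Q_\xi\Big\}\]
belongs to $N$. It is dense, since for nonzero $y\in Q_\alpha$ we may take a
nonzero $b\in\bigcup_{\xi<\mu}Q_\xi$ below $\pi_\mu(y)$, and then
$\pi_\mu(y\wedge b)=b$. By $(\circledast)$ this set has a member $z\in G\cap
N$ below $x$. Put $r=\pi_\mu(z)$ and choose $l\geq k$ with $r\in
Q_{\alpha_l}$. Note that $r\in G\cap N$. For almost all $n$ we have
\begin{itemize}
\item $A_{l,n}\subseteq A_{k,n}$, $j_nz\leq j_nx$ and $\rho^l_n(j_nr)\in G$,
\item $\gamma\leq j_n\mu<\alpha$ and
$\pi_{j_n\mu}(j_nz)=j_nr\in Q_{\alpha_l}$.
\end{itemize}
Fix such an $n$. The second item gives $\pi_\gamma(j_nz)=j_nr$.

Take $\rho'\in A_{l,n}$. Since $\rho'\in\bV$, the filter $(\rho')^{-1}[G]$ is
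generic, and it contains $j_nr$. By $(1)_\alpha$ and $\cf(\alpha)>\omega$ we
have $Q_\alpha=\bigcup_{\xi<\alpha}Q_\xi$. So \ref{orbit} gives
$\tau\in\Gamma_\alpha$ which is the identity on $Q_\gamma$ and satisfies
$\tau(j_nz)\in(\rho')^{-1}[G]$. The algebra $Q_\gamma$ includes $N\cap
Q_\alpha$, and it includes the range of every $e'\in E(\beta',\alpha)\cap N$
with $\beta'<\alpha$. Hence $\tau\in\Gamma^N_\alpha$. Now $\rho=\rho'\circ\tau$
belongs to $A_{l,n}$, and $\rho(j_nx)\in G$.
\end{proof}

Apply \ref{diagonal} with $\Delta=\Gamma^N_\alpha$ and $C=G\cap N$. The
resulting sequence $\bar\rho$ satisfies \ref{correction}(a), and
$\rho_n^e=\sigma_n$ for almost all $n$. If $\beta'<\alpha$ and $e'\in
E(\beta',\alpha)\cap M$, then $e'\in E(\beta',\alpha_k)$ for some $k$. So
$\bar\rho^{e'}$ differs from $(\bar\rho^k)^{e'}$ in finitely many terms. This
gives \ref{correction}(b) and completes the limit step.
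\medskip

\noindent{\sc Successor step.}\quad Let $\alpha=\gamma+1$, $S=S_\gamma$ and
$T=T_\gamma$. Let $N$ be a model with $\gamma\in N$. For $t\in T\cap N$ fix a
witness $(\beta_t,e_t,e'_t,X_t)\in N$ for $f_t$. When $N$ is part of a frame
with $\gamma,t\in M$, we choose the witness in $M$.

\begin{claim}
\label{cllink}
Let $t\in T\cap N$ and $\rho,\theta\in\Gamma^N_\gamma$. If
$\theta^{e_t}=\rho^{e'_t}$, then $f_t\circ\theta=\rho\circ f_t$.
\end{claim}

\begin{proof}[Proof of the Claim]
Since $X_t$ is countable, both $X_t$ and $f_t[X_t]$ are subsets of $N$. So
$\theta$ and $\rho$ fix them pointwise. Also, $\theta$ maps
$e_t[Q_{\beta_t}]$ onto itself. Hence $\theta$ maps $\dom(f_t)$ onto itself.
The embeddings $f_t\circ\theta$ and $\rho\circ f_t$ agree on $X_t$. They also
agree on $e_t[Q_{\beta_t}]$, because
\[f_t\circ\theta\circ e_t=e'_t\circ\theta^{e_t}=e'_t\circ\rho^{e'_t}
=\rho\circ f_t\circ e_t.\]
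These two sets completely generate $\dom(f_t)$.
\end{proof}

By \ref{cllink} and $(2)_\gamma$, for $t\in T\cap N$ the equation
$f_t\circ\theta=\rho\circ f_t$ can be solved in $\Gamma^N_\gamma$ for either
of $\rho,\theta$ when the other is given.

Call an automorphism $\psi$ of $S$ {\em fitting} if
\begin{itemize}
\item $\psi^+\in\Gamma_{\gamma+1}$ and $\psi\rest Q_\gamma\in\Gamma^N_\gamma$,
and
\item for each $t\in T\cap N$ there is $\theta\in\Gamma^N_\gamma$ with
$\psi\circ u_t=u_t\circ\theta$.
\end{itemize}
The fitting automorphisms form a group, and they fix every monomial in $N$.
The preceding observation and \ref{basic}(3), with $T'=T\cap N$, give the
following fact in $\bV$.
\begin{enumerate}
\item[$(\otimes)$] Let $\rho\in\Gamma^N_\gamma$ and let $F\subseteq T\cap N$
be finite. Suppose that $\theta_t\in\Gamma^N_\gamma$ and
$f_t\circ\theta_t=\rho\circ f_t$ for $t\in F$. Then $\rho$ extends to a
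fitting $\psi$ with $\psi\circ u_t=u_t\circ\theta_t$ for $t\in F$.
\end{enumerate}

Now let $N$ be part of a frame with $\gamma\in M$, and let $H\subseteq S$ be
generic. Put $H_*=H\cap Q_\gamma$ and $H_t=u_t^{-1}[H]$. A {\em matching
family} is a family in $\bV[H]$ which consists of a correction $\bar\rho$ for
$H_*$ and corrections $\bar\theta^t$ for $H_t$ (for $t\in T\cap M$), such that
for each $t\in T\cap M$
\[f_t\circ\theta^t_n=\rho_n\circ f_t\quad\mbox{for almost all }n.\]

\begin{claim}
\label{clmatch}
Every correction for $H_*$, and every correction for some $H_s$ with $s\in
T\cap M$, can be completed to a matching family. In particular, matching
families exist.
\end{claim}

\begin{proof}[Proof of the Claim]
Let $t\in T\cap M$. By (A1) we have $u_t\circ e_t=e'_t$, so
$e_t^{-1}[H_t]=(e'_t)^{-1}[H_*]$. If $\bar\rho$ is a correction for $H_*$,
then $\bar\rho^{e'_t}$ is a correction for this common filter. By
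$(3)_\gamma$, there is a correction $\bar\theta^t$ for $H_t$ with
$(\theta^t_n)^{e_t}=\rho_n^{e'_t}$ for almost all $n$. Now apply \ref{cllink}.
If $\bar\theta^s$ is given instead, first obtain $\bar\rho$ from it by the
symmetric argument, and then obtain $\bar\theta^t$ for $t\neq s$. All the
choices can be made in $\bV[H]$.
\end{proof}

\begin{claim}
\label{clamal}
For every matching family there is a sequence
$\langle\psi_n:n<\omega\rangle\in\bV[H]$ of fitting automorphisms such that
\begin{enumerate}
\item[(i)] $\psi_n$ extends $\rho_n$ for almost all $n$,
\item[(ii)] if $t\in T\cap M$, then $\psi_n\circ u_t=u_t\circ\theta^t_n$ for
almost all $n$,
\item[(iii)] if $x\in H\cap N$ is a monomial, then $\psi_n(j_nx)\in H$ for
almost all $n$.
\end{enumerate}
\end{claim}

\begin{proof}[Proof of the Claim]
Fix a finite $F\subseteq T\cap M$ and a monomial $x\in H\cap N$. By
\ref{diagonal}, it suffices to find, for almost all $n$, a fitting $\psi$
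which extends $\rho_n$ and satisfies $\psi(j_nx)\in H$ and $\psi\circ
u_t=u_t\circ\theta^t_n$ for $t\in F$. Enlarging $F$ if necessary, write
\[x=p\wedge\bigwedge_{t\in F}u_t(q_t)\wedge\bigwedge_{t\in F'}u_t(q_t),\]
where $F'\subseteq(T\cap N)\setminus M$ is finite and $p,q_t\in Q_\gamma\cap
N$. Since $u_t(q_t)\leq\hat f_t(q_t)$, we may assume that $p\leq\hat f_t(q_t)$
for $t\in F'$. Note that $f_t\notin M$ for $t\in F'$. Put
\[y_n=j_np\wedge\bigwedge_{t\in F}u_t(j_nq_t).\]
For almost all $n$ these expressions make sense and the following hold.
\begin{itemize}
\item $j_nx=y_n\wedge\bigwedge_{t\in F'}u_{j_nt}(j_nq_t)$.
\item The $j_nt$ for $t\in F'$ are distinct members of $T$, and they satisfy
$f_{j_nt}\notin N$ and $j_np\leq\hat f_{j_nt}(j_nq_t)$.
\item $\rho_n(j_np)\in H_*$.
\item $\theta^t_n(j_nq_t)\in H_t$ and $f_t\circ\theta^t_n=\rho_n\circ f_t$
for $t\in F$.
\end{itemize}
Fix such an $n$. By $(\otimes)$ there is a fitting $\psi'$ which extends
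$\rho_n$ and satisfies $\psi'\circ u_t=u_t\circ\theta^t_n$ for $t\in F$. Then
$\psi'(y_n)\in H$.

Consider the permutations of $T$ which preserve first coordinates and move
only pairs $(f,k)$ with $f\notin N$. Let $\Pi$ be the group of automorphisms
of $S$ that they induce by \ref{criterion}, with $\rho$ and all $\theta_t$
equal to the identity. Members of $\Pi$ are fitting, and they fix $Q_\gamma$
and each $u_t[Q_\gamma]$ with $t\in N$ pointwise. We show that
\[y_n=\bigvee_{\tau\in\Pi}\tau(j_nx).\]
The inequality $\geq$ holds because $\tau(y_n)=y_n$. For the converse, let
$z\leq y_n$ be a nonzero monomial. Each admissible map occurs in $T$
infinitely often. So some $\tau\in\Pi$ moves the indices $j_nt$ (for $t\in
F'$) to indices which do not occur in a fixed representation of $z$. By (A3),
\[\pi_\gamma(z\wedge\tau(j_nx))=\pi_\gamma(z)\wedge
\bigwedge_{t\in F'}\hat f_{j_nt}(j_nq_t)=\pi_\gamma(z)\neq0,\]
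where the second equality uses $\pi_\gamma(z)\leq j_np$. This proves the
formula for $y_n$.

The generic filter $(\psi')^{-1}[H]$ contains $y_n$, so it contains
$\tau(j_nx)$ for some $\tau\in\Pi$. Then $\psi=\psi'\circ\tau$ is as required.
\end{proof}

We can now prove $(1)_{\gamma+1}$. Suppose that $A$ is an uncountable
antichain of nonzero monomials. Take a frame with $\gamma,A\in M$. Since $M\in
N$, there is $x\in(A\cap N)\setminus M$. Let $H\subseteq S$ be generic with
$x\in H$, and apply \ref{clmatch} and \ref{clamal}. For large $n$ we have
$j_nx\in A$, $j_nx\neq x$ and $\psi_n(j_nx)\in H$. But also $\psi_n(x)=x\in
H$. Hence $x\wedge j_nx\neq0$, a contradiction. Thus $S$ is ccc, and so is
$Q_{\gamma+1}=S^+$.

Return to an arbitrary model $N$ with $\gamma\in N$, and let $\psi$ be
fitting. By $(\circledast)$, $\psi$ fixes all elements of $S\cap N$. So
$\psi^+$ fixes every $p\wedge[s,\dot g]$ with $p,\dot g\in N$, and by
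$(\circledast)$ again it fixes all elements of $Q_{\gamma+1}\cap N$. Each
member of $E(\beta',\gamma+1)\cap N$ with $\beta'\leq\gamma$ has the form
$e_1$ or $u_t\circ e_1$, with $e_1\in E(\beta',\gamma)\cap N$ and $t\in T\cap
N$. It follows that
\[\psi^+\in\Gamma^N_{\gamma+1}\quad\mbox{for every fitting }\psi.\]

For $(2)_{\gamma+1}$, write the given $e$ as $e_1$ or $u_t\circ e_1$ in this
way. By $(2)_\gamma$ there is $\theta\in\Gamma^N_\gamma$ with
$\theta^{e_1}=\sigma$. In the first case apply $(\otimes)$ to $\rho=\theta$
and $F=\emptyset$. In the second case choose $\rho\in\Gamma^N_\gamma$ with
$f_t\circ\theta=\rho\circ f_t$, and apply $(\otimes)$ to $F=\{t\}$. In both
cases the resulting $\psi$ satisfies $(\psi^+)^e=\sigma$.

For $(3)_{\gamma+1}$, let $H=G\cap S$. Write $e$ as $e_1$ or $u_t\circ e_1$,
now with $e_1,t\in M$. By $(3)_\gamma$ there is a correction for $H_*$ (in the
first case) or for $H_t$ (in the second case) which induces $\bar\sigma$ along
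$e_1$, up to finitely many terms. Complete it to a matching family, and let
$\langle\psi_n:n<\omega\rangle\in\bV[H]$ be given by \ref{clamal}. Then
$(\psi_n^+)^e=\sigma_n$ for almost all $n$. It remains to show that
$\langle\psi_n^+:n<\omega\rangle$ is a correction for $G$.

Let $\beta'\leq\gamma$ and $e'\in E(\beta',\gamma+1)\cap M$. By
\ref{clamal}(i,ii), the sequence $\langle(\psi_n^+)^{e'}:n<\omega\rangle$
agrees up to finitely many terms with a sequence induced by one member of the
matching family. That sequence belongs to $\bV[(e')^{-1}[G]]$. So
\ref{correction}(b) holds.

To check \ref{correction}(a), first note that by $(\circledast)$ the
conclusion of \ref{clamal}(iii) holds for every $x\in H\cap N$. By
$(\circledast)$ again, it is enough to treat $x=p\wedge[s,\dot g]\in G$ with
$p,\dot g\in N$. For almost all $n$, $j_n\dot g$ is an $S$--name for a member
of $\omega^\omega$, and
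\[\psi_n^+(j_nx)=\psi_n(j_np)\wedge[s,\psi_n(j_n\dot g)].\]
Let $g$ and $g_n$ be the interpretations of $\dot g$ and $\psi_n(j_n\dot g)$
by $H$. If $g(i)=k$, then $\lbv\dot g(i)=k\rbv\in H\cap N$. So for almost all
$n$
\[\lbv\psi_n(j_n\dot g)(i)=k\rbv=\psi_n\big(j_n\lbv\dot g(i)=k\rbv\big)\in H.\]
Thus $g_n\to g$ pointwise. The sequence of the $g_n$ belongs to $\bV[H]$, so
we may apply \ref{hechler} there. It shows that $[s,\psi_n(j_n\dot g)]\in G$
for almost all $n$. Since also $\psi_n(j_np)\in H$ for almost all $n$, we get
\ref{correction}(a). This completes the induction.
\end{proof}

\section{The Baire property}
By \ref{ccc}, the algebra $Q_\lambda$ is ccc. Since $\lambda$ is regular and
uncountable, $Q_\lambda=\bigcup_{\beta<\lambda}Q_\beta$. Let $G\subseteq
Q_\lambda$ be generic and put $G_\beta=G\cap Q_\beta$. Every sequence of
ordinals of length less than $\lambda$ in $\bV[G]$ has a name that involves
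fewer than $\lambda$ elements of $Q_\lambda$. Hence it belongs to
$\bV[G_\beta]$ for some $\beta<\lambda$.

The following argument goes back to Truss \cite{Tr77}.

\begin{lemma}
\label{comeager}
For every $\beta<\lambda$, the Cohen reals over $\bV[G_\beta]$ form a comeager
subset of $2^\omega$ in $\bV[G]$.
\end{lemma}

\begin{proof}
Let $c\in\bV[G_{\beta+1}]$ be a Cohen real over $\bV[G_\beta]$, and let
$\langle c_k:k<\omega\rangle\in\bV[G_{\beta+1}]$ list its finite
modifications. Let $d\in\bV[G_{\beta+2}]$ be dominating over
$\bV[G_{\beta+1}]$. The set
\[Y=\{x\in2^\omega:x\rest d(k)=c_k\rest d(k)\mbox{ for infinitely many }k\}\]
is a dense $G_\delta$. Let $U$ be a dense open set coded in $\bV[G_\beta]$.
Each $c_k$ belongs to $U$, so there is a least $h(k)$ such that all extensions
of $c_k\rest h(k)$ belong to $U$. As $h\in\bV[G_{\beta+1}]$, we have $h(k)\leq
d(k)$ for almost all $k$. Therefore $Y\subseteq U$.
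\end{proof}

\begin{theorem}
\label{baire}
Let $\beta<\lambda$. In $\bV[G]$, every subset of $2^\omega$ which is
definable from a parameter in $\bV[G_\beta]$ has the Baire property.
\end{theorem}

\begin{proof}
Let the set be $\{x\in2^\omega:\phi(x,\dot a^G)\}$, where $\dot a$ is a
$Q_\beta$--name. Let $C\supseteq Q_\beta$ be the complete algebra of the
product of $Q_\beta$ with Cohen forcing $2^{<\omega}$. For $s\in2^{<\omega}$
let $[s]\in C$ be the corresponding condition.

A {\em Cohen embedding} is an embedding $k:C\to Q_\lambda$ which is the
identity on $Q_\beta$. It determines a name $\dot z_k$ by $\lbv s\subseteq\dot
z_k\rbv=k([s])$. Put
\[v^0_k=\lbv\phi(\dot z_k,\dot a)\rbv,\qquad
v^1_k=\lbv\neg\phi(\dot z_k,\dot a)\rbv,\qquad
w^\ell_k=k^{-1}\big(\pi_{k[C]}(v^\ell_k)\big)\in C.\]
For $\ell<2$ let $w^\ell$ be the join of the $w^\ell_k$ over all Cohen
embeddings $k$.

\begin{claim}
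\label{cluniform}
For every Cohen embedding $k$ we have $v^0_k=k(w^0)$.
\end{claim}

\begin{proof}[Proof of the Claim]
We have $v^\ell_k\leq k(w^\ell)$, and $v^0_k,v^1_k$ are complements. So it is
enough to show that $w^0\wedge w^1=0$. Otherwise there are Cohen embeddings
$k_0,k_1$ with $w^0_{k_0}\wedge w^1_{k_1}\neq0$. Choose $\alpha$ with
$\beta<\alpha<\lambda$ such that $Q_\alpha$ contains $v^0_{k_0}$, $v^1_{k_1}$
and all $k_\ell([s])$. Then $f=k_0\circ k_1^{-1}$ is an admissible partial
embedding of $Q_\alpha$, with witness
\[\big(\beta,\ \id,\ \id,\ \{k_1([s]):s\in2^{<\omega}\}\big).\]
The element $\hat f(v^1_{k_1})=k_0(w^1_{k_1})$ of $k_0[C]$ is compatible with
$\pi_{k_0[C]}(v^0_{k_0})$, and hence with $v^0_{k_0}$. By \ref{homog}, $f$
extends to an automorphism $\rho$ of $Q_\lambda$ with
$v^0_{k_0}\wedge\rho(v^1_{k_1})\neq0$. But $\rho$ fixes $\dot a$ and maps
$\dot z_{k_1}$ to $\dot z_{k_0}$. Hence $\rho(v^1_{k_1})=v^1_{k_0}$, a
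contradiction.
\end{proof}

\begin{claim}
\label{clevery}
Every $c\in2^\omega\cap\bV[G]$ which is Cohen over $\bV[G_\beta]$ equals $\dot
z_k^G$ for some Cohen embedding $k$.
\end{claim}

\begin{proof}[Proof of the Claim]
Choose a name $\dot x$ for $c$ and a condition $q\in G$ forcing that $\dot x$
is Cohen over $\bV[\dot G_\beta]$. Let $\dot y$ be a name for a Cohen real
over $\bV[\dot G_\beta]$, and let $i=\dot y^G(0)$. Define a name $\dot z$ to
be $\dot x$ if $q\in\dot G$ and $\dot y(0)=i$, and to be $\langle\dot
y(n+1):n<\omega\rangle$ otherwise. Then $\dot z^G=c$, and $\dot z$ is forced
to be Cohen over $\bV[\dot G_\beta]$. So the pair $(\dot G_\beta,\dot z)$
induces a complete homomorphism $k:C\to Q_\lambda$ which is the identity on
$Q_\beta$. It is injective, because for nonzero $b\in Q_\beta$ and
$s\in2^{<\omega}$ we have
\[k(b\wedge[s])\geq b\wedge
\lbv\langle1-i\rangle^\frown s\subseteq\dot y\rbv\neq0.\qedhere\]
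\end{proof}

Consider the open set
\[O=\{x\in2^\omega:b\wedge[s]\leq w^0\mbox{ for some }b\in G_\beta
\mbox{ and some finite }s\subseteq x\}.\]
Let $c$ be Cohen over $\bV[G_\beta]$, and write $c=\dot z_k^G$ by
\ref{clevery}. By \ref{cluniform} and the genericity of $k^{-1}[G]$,
\[\bV[G]\models\phi(c,\dot a^G)\quad\Longleftrightarrow\quad k(w^0)\in G
\quad\Longleftrightarrow\quad c\in O.\]
By \ref{comeager}, our set differs from $O$ by a meager set.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We work in $\bV[G]$.

(1)\quad Every sequence of ordinals of length less than $\lambda$ belongs to
some $\bV[G_\beta]$, so \ref{baire} applies.

(2)\quad For $\beta<\lambda$ let $Z_\beta$ be the set of reals which are not
Cohen over $\bV[G_\beta]$. These sets increase with $\beta$, and they are
meager by \ref{comeager}. Each meager Borel set is coded in some
$\bV[G_\beta]$, so it is included in $Z_\beta$. Thus $\langle
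Z_\beta:\beta<\lambda\rangle$ is a cofinal chain in $\cM$ whose union is
$2^\omega$. As $\lambda$ is regular, $\add(\cM)=\cof(\cM)=\lambda$.

(3)\quad Let ${\bf W}$ be the class of sets which are hereditarily definable
from a $\kappa$--sequence of ordinals. As in \cite{So70} for $\kappa=\omega$,
this is an inner model of $\ZF$. It is closed under $\kappa$--sequences,
because we may choose defining sequences for $\kappa$ many of its members and
merge them into one. Hence the sequences required by $\DC_\kappa$, which exist
in $\bV[G]$, belong to ${\bf W}$. By (1), every set of reals in ${\bf W}$ has
the Baire property in $\bV[G]$. This is witnessed by Borel codes, and ${\bf
W}$ contains all reals. So ${\bf W}\models\BP$.
\end{proof}

The model ${\bf W}$ has the same cardinals as $\bV$ up to and including
$\kappa^+$. In particular, taking $\kappa=\omega_1$ answers Problem
\ref{woodin}. For $\kappa\geq\omega_1$, the model ${\bf W}$ has a
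non-measurable set by \ref{shelah}(2).

We also get the following consequence for ZFC. Here $\cI_{\mathfrak p}$ is the
$\sigma$--ideal which \cite{RoSh:845} associates with a regular universality
parameter $\mathfrak p$.

\begin{corollary}
Let $\lambda$ be regular and uncountable in ${\bf L}$. There is a ccc
extension of ${\bf L}$ in which all projective sets have the Baire property
and
\[\add(\cM)=\add(\cI_{\mathfrak p})=\cof(\cI_{\mathfrak p})=\cof(\cM)=\lambda\]
for every regular universality parameter $\mathfrak p$.
\end{corollary}

\begin{proof}
Apply \ref{main} in ${\bf L}$, and use the inequalities
$\add(\cM)\leq\add(\cI_{\mathfrak p})$ and $\cof(\cI_{\mathfrak
p})\leq\cof(\cM)$ proved in the last section of \cite{RoSh:845}.
\end{proof}

In each of the models ${\bf W}$ we obtained choice only for families of a
bounded size. Our method does not settle whether this bound can be removed.

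\begin{problem}
Is $\ZF+\BP$ consistent with the statement that every well-orderable family of
nonempty sets has a choice function?
\end{problem}

\end{document}
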